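\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\L{{\mathbb L}}
\def\V{{\mathbb V}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cO{{\mathcal O}}
\def\G{{\mathcal G}}
\def\M{{\mathcal M}}
\def\U{{\mathcal U}}
\def\Mbar{\overline{\mathcal M}}
\def\fc{{\mathfrak c}}
\def\fd{{\mathfrak d}}
\def\fu{{\mathfrak u}}

\newcommand\End{\operatorname{End}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ad{\operatorname{ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Unipotent Superrigidity of the Mapping Class Groups}
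\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

The superrigidity theorem \cite[\S16]{bms}, \cite{margulis} says that,
when $g\ge 2$, a finite dimensional complex representation of the
symplectic group $Sp_g(\Z)\subset GL_{2g}(\Z)$ agrees on a subgroup of
finite index with a rational representation of the algebraic group
$Sp_g$. If the transvections act unipotently, the two agree everywhere,
because the transvections generate and a unipotent matrix has only one
unipotent $m$th root.

In this paper we prove the corresponding statement for mapping class
groups of genus $g\ge 5$, with Dehn twists in place of transvections.
No restriction is placed on the dimension of the representation.

Write $\Gamma_g$, $\Gamma_g^1$ and $\Gamma_{g,1}$ for the mapping class
groups of a genus $g$ surface which is, respectively, closed, closed with
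one marked point, and compact with one boundary component. Each maps onto
$Sp_g(\Z)$, and the kernel is its Torelli group. The {\it relative
completion} of one of these groups is the universal extension of $Sp_g$ by
a prounipotent group to which this homomorphism lifts. All representations
will be complex and finite dimensional.

\begin{theorem}\label{main}
Suppose that $g\ge 5$ and that $\rho$ is a representation of $\Gamma_g$,
$\Gamma_g^1$ or $\Gamma_{g,1}$. The following are equivalent:
\begin{enumerate}
\item the Dehn twist about a non-separating curve acts unipotently;
\item every composition factor of $\rho$ is the pullback of a rational
representation of $Sp_g$;
\item $\rho$ comes from a rational representation of the relative
completion.
\end{enumerate}
In particular, if one non-separating Dehn twist acts unipotently, then so
does the entire Torelli group.
\end{theorem}

It is a long-standing question whether mapping class groups are linear
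\cite[Question~1.1]{margalit}. Since Torelli groups are not nilpotent, we
obtain a negative answer for this class of representations.

\begin{corollary}
When $g\ge 5$, none of $\Gamma_g$, $\Gamma_g^1$, $\Gamma_{g,1}$ has a
faithful representation in which a non-separating Dehn twist is unipotent.
\qed
\end{corollary}

In genus $\ge 3$, some {\it power} of each Dehn twist is unipotent in every
representation \cite{bridson,aramayona-souto}. So the hypothesis cannot be
relaxed to allow powers; the adjoints of the quantum representations would
be counterexamples. We do not settle the linearity question in general, nor
do we treat genus 3 or 4.

Earlier classification theorems bound the dimension in terms of the genus.
Franks and Handel \cite{franks-handel} and Korkmaz \cite{korkmaz} dealt with
dimensions $\le 2g$, Kasahara \cite{kasahara} with dimension $2g+1$, and
Kaufmann, Salter, Zhang and Zhong \cite{kszz} with dimensions $\le 3g-3$.
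One step in \cite{kszz} is to show that non-separating twists are unipotent
up to dimension $4g-3$. More recently, Brevidelli \cite{brevidelli} has
studied kernels up to dimension $g(g-1)$ and has proposed a systematic study
of what he calls order-2 unipotent representations; see also
\cite{dimensions}.

The relative completion of $\Gamma_g$ was computed by Hain
\cite{hain:torelli,hain:kahler}, so Theorem~\ref{main} reduces the
classification of these representations to linear algebra. Let $V(\lambda)$
be the irreducible $Sp_g$ module of highest weight $\lambda$, and
$\lambda_1,\dots,\lambda_g$ the fundamental weights. The module
$V(2\lambda_2)$ occurs once in $\Lambda^2V(\lambda_3)$. Let $Q_g$ be the sum
of the other irreducible summands.

\begin{theorem}\label{linear_algebra}
When $g\ge 5$, the category of representations of $\Gamma_g$ in which the
non-separating twists are unipotent is equivalent to the category of pairs
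$(V,x)$, where $V$ is a rational representation of $Sp_g$ and
$x : V(\lambda_3) \to \End V$ is an equivariant linear map such that
$a\wedge b\mapsto [x(a),x(b)]$ vanishes on $Q_g$.
\end{theorem}

There is also a geometric form. Let $\M_g$ be the moduli orbifold of smooth
curves, and $\Delta_0$ the divisor of irreducible nodal curves in its
Deligne--Mumford compactification.

\begin{theorem}\label{geometric}
Suppose that $g\ge 5$. A polarized $\Q$-variation of Hodge structure over
$\M_g$ with unipotent monodromy about $\Delta_0$ is of the form
$\bigoplus_\lambda \V(\lambda)\otimes A_\lambda$, where $\V(\lambda)$ is the
standard variation attached to $V(\lambda)$ and each $A_\lambda$ is constant.
An abelian scheme over $\M_g$ with semistable reduction along $\Delta_0$ is
isogenous to the product of a power of the universal jacobian and a constant
abelian variety.
\end{theorem}

This should be compared with the rigidity theorems for the period map in
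\cite{farb,zhong,morris}.

The proof uses non-abelian Hodge theory, together with a first order
property of the boundary of moduli space. Glue two curves $A$ and $C$ at
points $q\in A$ and $p\in C$, and let $q$ run over $A$. If $A$ has genus
$\ge 2$, every holomorphic field of cotangent vectors to moduli space along
this family annihilates the direction in which $p$ moves. The reason is that
$A$ has no affine connection. When the twist about the node is unipotent, we
apply this to the Higgs field of a semisimple representation. It follows that
the mapping classes which push $p$ around $C$ act unipotently
(Sections~\ref{first_order} and \ref{pushing}). We then show that the
monodromy weight filtration of a certain system of separating curves is
invariant under the whole mapping class group, and is therefore trivial
(Sections~\ref{genus_two} and \ref{proof}).

The analytic results we need are due to Mochizuki
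\cite{mochizuki:nilp,mochizuki:tame}. The first order obstruction is a
relative of the one used by Keel \cite{keel} to show that the relative
dualizing sheaf of the universal curve is not semiample in characteristic
zero. Weight filtrations attached to curve systems were studied for relative
completions by Hain \cite{hain:weights}. Hanany \cite[\S4]{hanany} uses
Mochizuki's theorems to prove that a weight filtration is invariant, and
hence trivial, in his work on representations of $\Aut F_n$;
Lemma~\ref{absorb} is a form of his argument.

\section{Review of Harmonic Bundles}
\label{review}

A {\it harmonic bundle} on a complex manifold is a flat bundle with a
pluriharmonic metric. It has an underlying Higgs bundle $(E,\theta)$, and its
monodromy is unitary if $\theta=0$. Over a smooth projective variety we shall
use the following results of Corlette and Simpson \cite{corlette,simpson}.
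Harmonic bundles give an equivalence between semisimple local systems and
polystable Higgs bundles with vanishing Chern classes, compatible with tensor
products and pullbacks. In particular, flat endomorphisms commute with
$\theta$. Over a projective curve, a Higgs subbundle of degree 0 of a harmonic
bundle is a flat subbundle.

For a smooth projective curve $C$, set $F(C) = C\times C - \text{diagonal}$.

\begin{lemma}\label{config}
Suppose that $C$ has genus $\ge 2$.
\begin{enumerate}
\item There is a smooth connected projective curve $B\subset F(C)$ such that
$\pi_1(B)\to\pi_1(F(C))$ is surjective. Both projections $B\to C$ are
non-constant.
\item Every flat endomorphism of a harmonic bundle over $F(C)$ commutes with
its Higgs field.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference map $C\times C\to\Jac C$ is generically an immersion, and its
fiber over 0 is the diagonal. Imbed $\Jac C$ in a projective space. A general
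hyperplane misses 0, so its inverse image $B$ is a projective curve in $F(C)$.
By Bertini's theorem and \cite[Theorem~1.1]{fulton-lazarsfeld}, $B$ is smooth
and connected and $\pi_1(B)\to\pi_1(F(C))$ is surjective. The projections are
non-constant as the fibers of $F(C)\to C$ are affine.

A flat endomorphism commutes with $\theta(v)$ whenever $v$ is tangent to such
a curve $B$. As the hyperplane varies, these vectors fill out a dense subset
of the tangent bundle of $F(C)$.
\end{proof}

From now on, $S$ is a closed surface of genus $g\ge 5$ with one marked point,
$\Gamma = \Gamma_g^1$ is its mapping class group, and $\tau_c$ is the Dehn
twist about a simple closed curve $c$. Until the last paragraph of
Section~\ref{proof}, {\it we fix a semisimple representation
$\rho:\Gamma\to GL(V)$ in which the non-separating twists are unipotent.}

Call $c$ {\it unipotent} if $\rho(\tau_c)$ is. A {\it unipotent system} is a
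set $\fc=\{c_1,\dots,c_r\}$ of disjoint, essential, pairwise non-isotopic
unipotent curves in the marked surface. Set
$$
N_\fc = \sum_i \log\rho(\tau_{c_i})
$$
and let $W(\fc)$ be the weight filtration of this nilpotent endomorphism,
centered at 0. Let $\Gamma_\fc$ be the subgroup of $\Gamma$ generated by the
mapping classes supported on the components of $S-\fc$. It centralizes each
$\tau_{c_i}$, and so preserves $W(\fc)$.

Let $\Mbar$ be the moduli stack of stable one-pointed curves of genus $g$, and
$D$ its boundary divisor. We regard $V$ as a local system on $\Mbar-D$. The
stable curves obtained by pinching $\fc$ are parameterized by the product
$Z=Z_\fc$ of the moduli spaces of the components of $S-\fc$. Its fundamental
group is the quotient of $\Gamma_\fc$ by the twists $\tau_{c_i}$. At a point
of $Z$, the stack $\Mbar$ has local coordinates
$(t_1,\dots,t_r,z_1,\dots,z_m)$, where $t_i$ smooths the $i$th node, $D$ is
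given by $t_1\cdots t_r=0$, and $Z$ by $t_1=\dots=t_r=0$.

\begin{theorem}[Mochizuki]\label{mochizuki}
The local system $V$ underlies a tame harmonic bundle, and the following hold
for each unipotent system $\fc$.
\begin{enumerate}
\item The action of $\Gamma_\fc$ on $\Gr^{W(\fc)}V$ is semisimple.
\item If $\fd\supseteq\fc$ is a unipotent system, the filtration that $W(\fd)$
induces on $\Gr_k^{W(\fc)}V$ is the weight filtration, centered at $k$, of the
endomorphism induced by $N_\fd$.
\item Near $Z$, the Higgs bundle extends canonically to a holomorphic vector
bundle $E$ with logarithmic Higgs field
$$
\theta = \sum_{i=1}^r R_i\,\frac{dt_i}{t_i} + \sum_{a=1}^m \Theta_a\, dz_a.
$$
Along $Z$ the $R_i$ are nilpotent, the weight filtration $W$ of $\sum R_i$ is
a filtration of $E|_Z$ by subbundles, and $R_iW_k\subseteq W_{k-1}$.
\item The Higgs bundle $\Gr^W_k(E|_Z)$ underlies a harmonic bundle on $Z$
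whose monodromy representation is $\Gr_k^{W(\fc)}V$.
\qed
\end{enumerate}
\end{theorem}

\begin{remark}
Here is where these assertions come from. Over a level cover, $V$ has a tame,
pure imaginary, pluriharmonic metric, unique up to flat automorphisms
\cite[Part~5]{mochizuki:tame}. It can therefore be chosen invariant under the
finite covering group, and it descends to the stack. Where the local monodromy
is unipotent, it is nilpotent with trivial parabolic structure in the sense of
\cite{mochizuki:nilp}.

Assertion (1) is the semisimplicity of graded nearby cycles
\cite[Theorem~19.49]{mochizuki:tame} (see also \cite[\S9.3]{bbt}), applied on
a finite cover to the exceptional divisor of the blow-up of the stratum. The
others are local, and are applied in the charts of $\Mbar$. Assertion (2) is
\cite[Theorem~1.2]{mochizuki:nilp}, and (3) is contained in the prolongation
and constancy theorems of that paper. Assertion (4) is the limiting mixed
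twistor theorem \cite[Chapters~11, 12]{mochizuki:tame}, taken along $Z$. The
weight graded pieces of the limit twistor structures are pure and polarized.
The residues vanish on them, so the $\lambda$-connections make them polarized
variations of twistor structure over $Z$, that is, harmonic bundles. At
$\lambda=0$ and $\lambda=1$ one finds the Higgs bundle and the local system of
(4).
\end{remark}

We say that a subgroup of $\Gamma$ {\it acts unipotently} if its image under
$\rho$ is conjugate to a group of unipotent upper triangular matrices. A normal
subgroup that acts unipotently on a semisimple module acts trivially on it. So,
by (1), {\it a normal subgroup of $\Gamma_\fc$ that acts unipotently is trivial
on $\Gr^{W(\fc)}V$.} This applies, for example, to the twists about the curves
in $\fc$.

\begin{lemma}\label{absorb}
Suppose that $\fc\subseteq\fd$ are unipotent systems. If $\tau_d$ acts
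trivially on $\Gr^{W(\fc)}V$ for all $d\in\fd$, then $W(\fd)=W(\fc)$.
\end{lemma}

\begin{proof}
The endomorphism induced by $N_\fd$ is zero. By (\ref{mochizuki})(2),
$\Gr_j^{W(\fd)}\Gr_k^{W(\fc)}V$ vanishes unless $j=k$, so the two filtrations
coincide.
\end{proof}

\section{A First Order Obstruction}
\label{first_order}

Fix a unipotent system $\fc$, and single out its first curve. Let $\Omega$ be
the quotient of $\Omega^1_{\Mbar}|_Z$ by the span of $dt_2,\dots,dt_r$. This is
the restriction to $Z$ of the cotangent bundle of the locus
$Z'=\{t_2=\dots=t_r=0\}$, in which $Z$ is a divisor. Note that these are
ordinary, not logarithmic, cotangent vectors. We first use the Higgs field to
construct elements of $\Omega$.

\begin{lemma}\label{covector}
Suppose that $z\in Z$, and that $s\in\End E_z$ preserves $W$ and commutes with
$R_1(z)$. Choose a frame of $E$ near $z$ that is adapted to $W$ along $Z$. Then
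the value at $z$ of
$$
\alpha(s) = \tr\Big(s\,\frac{\partial R_1}{\partial t_1}\Big)dt_1
+ \sum_a \tr(s\,\Theta_a)\,dz_a
$$
is an element of $\Omega_z$ that is independent of the frame and of the
coordinates. It depends holomorphically on $(z,s)$. If $v\in T_zZ$ and $\xi$ is
any logarithmic tangent vector that lifts $v$, then
$\langle\alpha(s),v\rangle = \tr(s\,\theta(\xi))$.
\end{lemma}

\begin{proof}
In an adapted frame, the matrices $R_i(z)$ and $\partial R_1/\partial z_a(z)$
lower $W$, while $s$ preserves it. Thus
\begin{equation}\label{traces}
\tr(sR_i) = \tr(s\,\partial R_1/\partial z_a) = 0
\end{equation}
at $z$. This gives the last assertion.

Let $\nu(u)$ be a holomorphic arc in $Z'$ that is transverse to $Z$ at
$\nu(0)=z$. Choose a section $\xi$ of $\nu^\ast T_{\Mbar}(-\log D)$ that lifts
$u\,d\nu/du$ and whose value at 0 is the Euler vector
$t_1\partial/\partial t_1$. These conditions do not depend on the coordinates.
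We have
$$
M(u) := \theta(\xi(u)) = \sum_i h_i(u)R_i(\nu(u))
+ u\sum_a \frac{dz_a}{du}\,\Theta_a(\nu(u)),
$$
where $h_1(0)=1$ and $h_i(0)=0$ when $i>1$. Differentiating and using
(\ref{traces}), we find that
$$
\tr\big(sM'(0)\big) = \langle\alpha(s),\nu'(0)\rangle.
$$
The left hand side makes no reference to coordinates. A change of frame
conjugates $s$ and $M'(0)$, and adds to the latter a commutator with
$M(0)=R_1(z)$. This does not affect the trace, since $s$ commutes with
$R_1(z)$. The result follows as the vectors $\nu'(0)$ span $T_zZ'$.
\end{proof}

Next we consider complete curves in $Z$ along which one branch of the first
node moves.

\begin{lemma}\label{obstruction}
Let $B$ be a smooth connected projective curve and $B\to Z$ a family of stable
curves. Suppose that, in the fiber over $b$, the first node joins a point
$q(b)$ of a fixed smooth component $A$ to a fixed point $p$ of another fixed
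smooth component $C$. If $A$ has genus $\ge 2$ and $q:B\to A$ is non-constant,
then every holomorphic section $\alpha$ of $\Omega$ over $B$ annihilates the
tangent vector $\partial_p$ of $Z$ that moves $p$ on $C$.
\end{lemma}

\begin{proof}
The cotangent space of $\Mbar$ at a pointed stable curve $(X,x)$ is
$H^0(X,\Omega^1_X\otimes\omega_X(x))$, and $dt_i$ corresponds to a torsion
section supported at the $i$th node \cite[Chapter~XI]{acg}. So $\alpha(b)$ has
a well defined germ at the first node.

Fix a coordinate $w$ on $C$ at $p$, and let $u$ be a coordinate on $A$ at
$q(b)$. Near the node, $X$ is the curve $uw=0$, and $\omega_X$ is generated by
the section $\eta_u$ that equals $du/u$ on $A$ and $-dw/w$ on $C$. The germ of
$\alpha(b)$ can be written uniquely as
$$
\big(f(u)\,du + h(w)\,dw + \kappa\, u\,dw\big)\otimes\eta_u,
\qquad \kappa\in\C.
$$
On $C$ this is a quadratic differential with at most a simple pole at $p$, and
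$\langle\alpha(b),\partial_p\rangle$ is a non-zero multiple of $h(0)$. Since
$h(0)$ is a holomorphic function on $B$, it is constant. Suppose that it is not
zero.

Replace $u$ by $\tilde u=\mu(u+eu^2+\cdots)$. Then
$\eta_{\tilde u}=(1+eu+\cdots)\eta_u$. Since $u^2dw=0$, the new coefficients
satisfy
$$
\tilde h = h, \qquad \mu\tilde\kappa = \kappa - e\,h(0).
$$
There is thus exactly one value of $e$ for which $\tilde\kappa=0$. In other
words, $\alpha(b)$ determines a 2-jet of a coordinate at $q(b)$, up to scale,
and this varies holomorphically with $b$.

The 2-jets of coordinates up to scale form a torsor under $\Omega^1_A$. Its
sections are the holomorphic affine connections on $A$, and its class in
$H^1(A,\Omega_A^1)$ is a non-zero multiple of $c_1(A)$ \cite[\S9]{gunning}. We
have shown that this class vanishes in $H^1(B,q^\ast\Omega^1_A)$. But the trace
map shows that $q^\ast$ is injective on $H^1(A,\Omega^1_A)$. This is a
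contradiction, as $c_1(A)\neq 0$.
\end{proof}

\begin{remark}
Adjoining a root of $t_1$ splits the extension
$0\to\cO\,dt_1\to\Omega\to\Omega^1_Z\to 0$, and the lemma then fails. This is
why it matters that the twist itself, and not just a power of it, is unipotent.
\end{remark}

\section{Pushing Subgroups}
\label{pushing}

Suppose that $\Sigma$ is a subsurface of $S$ of genus $\ge 2$ and that $c$ is
one of its boundary components. Let $\widehat\Sigma$ be obtained by capping $c$
with a disk and deleting the marked point, if $\Sigma$ contains it. The {\it
pushing group} $P(\Sigma,c)$ is the kernel of the homomorphism from the mapping
class group of $\Sigma$ to that of $\widehat\Sigma$. It is a central extension
$$
1\to\langle\tau_c\rangle\to P(\Sigma,c)\to\pi_1(\widehat\Sigma)\to 1.
$$
If $c$, $d$, $e$ bound an unmarked pair of pants in $\Sigma$, then
$\tau_e\tau_d^{-1}$ lies in $P(\Sigma,c)$. Each non-separating simple loop in
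$\widehat\Sigma$ is the image of such an element, with $d$ and $e$
non-separating \cite[\S4.2]{farb-margalit}.

By a {\it special point} of a component of $S-\fc$ we mean one of its ends, or
the marked point if the component contains it. The following result is the
heart of the paper.

\begin{proposition}\label{push}
Suppose that $\fc$ is a unipotent system and that $c\in\fc$ lies between two
distinct components $\Sigma$ and $\Sigma'$ of $S-\fc$, both of genus $\ge 2$.
If $\Sigma$ has two special points and $\Sigma'$ has at most two, then
$P(\Sigma,c)$ acts unipotently.
\end{proposition}

We give the proof in four steps. Number the curves so that $c=c_1$.

\subsection{A complete surface in the boundary}
Choose smooth projective curves $A$ and $C$ with the genera of $\Sigma'$ and
$\Sigma$. If $\Sigma'$ has one special point, set $B=A$. Otherwise let
$B\subset F(A)$ be a curve as in (\ref{config}). In either case $B$
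parameterizes positions of the special points on $A$, and the point $q$ that
corresponds to $c$ is non-constant. Set $F=F(C)$. Its points $(p,p')$ give the
positions of the special points on $C$, with $p$ corresponding to $c$. Fixing
the moduli of any other components, we obtain a map
$$
B\times F\to Z.
$$
We pull back $E$, $W$ and $\theta$ without changing notation.

The normal line $\partial/\partial t_i$ is the tensor product of the tangent
lines of the two branches of the $i$th node. Over $B\times F$ it is therefore
an external product $L_i\boxtimes L_i'$. Now $T_{\Mbar}(-\log D)|_Z$ is the
Atiyah bundle of the principal $(\C^\ast)^r$ bundle associated to these normal
lines. Let
$$
0\to\cO_F^r\to\cT_F\to TF\to 0
$$
be the Atiyah bundle associated to $L_1',\dots,L_r'$. Its pullback to
$B\times F$ maps to $T_{\Mbar}(-\log D)$, the standard basis of $\cO_F^r$ going
to the Euler vectors. Each $\xi\in\cT_F$ over $y\in F$ thus gives a holomorphic
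endomorphism $\theta(\xi)$ of $E$ over all of $B\times\{y\}$. Since
$\theta\wedge\theta=0$, these endomorphisms commute with each other and with
the $R_i$. In particular they preserve $W$.

Choose $B'\subset F$ as in (\ref{config}). Set $Y=B\times B'$ and let
$\pi:Y\to B'$ be the projection.

\subsection{An algebra of endomorphisms}
Let $\cT\subset\cT_F|_{B'}$ be the inverse image of $TB'$. By a {\it $\cT$
module} we mean a coherent sheaf $M$ on $B'$ with an $\cO$-linear map
$\cT\otimes M\to M$. Higgs bundles on $B'$ are $\cT$ modules via $\cT\to TB'$.
Call a $\cT$ module {\it admissible} if it has a finite filtration by
submodules whose graded quotients are stable Higgs bundles of degree 0.
Admissible modules are locally free and are closed under extensions.

{\it The kernel, image and cokernel of a morphism $\phi:M\to M'$ of admissible
modules are admissible.} Indeed, let $M_1$ be the first step of the filtration
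of $M$. If $\phi(M_1)\neq 0$, let $M_j'$ be the first step of the filtration of
$M'$ that contains it. Then $M_1\to M_j'/M_{j-1}'$ is a non-zero map of stable
Higgs bundles of degree 0, and hence an isomorphism. So $\phi$ is zero or
injective on $M_1$, and $M'/\phi(M_1)$ is admissible. The assertion follows by
applying induction to $M/M_1\to M'/\phi(M_1)$.

The commutators with the $\theta(\xi)$ give an action of $\cT$ on the direct
images of $W_k\End E$ and $\Gr^W_k\End E$ under $\pi$. By (\ref{mochizuki})(4),
$\Gr^W_k\End E$ underlies a harmonic bundle on $Y$. A semisimple representation
of $\pi_1(B)\times\pi_1(B')$ is a sum of external tensor products of irreducible
representations. Therefore
$$
\Gr^W_k\End E|_Y\cong\bigoplus_j E_j\boxtimes E_j'
$$
as Higgs bundles, where the $E_j'$ are stable of degree 0. It follows that
$$
R^i\pi_\ast\Gr^W_k\End E\cong\bigoplus_j H^i(B,E_j)\otimes E_j'
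$$
is admissible for all $i$. By the long exact sequences of direct images and
induction on $k$, so is each $R^i\pi_\ast W_k\End E$. Since $\ad R_1$ commutes
with the action of $\cT$, the sheaf of algebras
$$
\cA = \ker\big\{\ad R_1:\pi_\ast W_0\End E\to\pi_\ast W_0\End E\big\}
$$
is admissible.

\subsection{The trace form}
Fix $b\in B$, and let $G$ be the harmonic bundle $\Gr^WE$ over $\{b\}\times F$.
Restricting to $\{b\}\times B'$ and passing to graded quotients defines a map
$\cA\to\End G|_{B'}$. It is a homomorphism of algebras and of $\cT$ modules, and
it preserves traces. Let $\cB$ be its image, and let $\cR$ be the kernel of the
map $\cB\to\cB^\ast$ given by the trace form. Both are admissible. They are
therefore Higgs subbundles of degree 0 of $\End G|_{B'}$, and so are flat
subbundles.

Fix $y\in B'$. The fiber $\cR_y$ is an ideal in the matrix algebra $\cB_y$. All
positive powers of its elements have trace zero, so it is a nilpotent ideal.

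Let $\xi$ be a section of $\cT_F|_{B'}$ near $y$ that lifts $\partial_p$. Then
$\theta(\xi)$ is a local section of $\cA$. Its image in $\cB_y$ is the value
$\Theta$ of the Higgs field of $G$ on $\partial_p$. If $s$ is any section of
$\cA$ near $y$, then (\ref{covector}) gives a holomorphic section $\alpha(s)$ of
$\Omega$ over $B\times\{y\}$. By (\ref{obstruction}),
$$
\tr\big(s\,\theta(\xi)\big)=\langle\alpha(s),\partial_p\rangle=0
$$
along $B\times\{y\}$. That is, $\Theta\in\cR_y$.

\subsection{Conclusion}
The subspaces $\cR_y^jG_y$ form a finite decreasing filtration of $G_y$ that is
invariant under $\pi_1(B')$. This group acts semisimply, so we can choose
invariant complements $G_j$ of $\cR_y^{j+1}G_y$ in $\cR_y^jG_y$. Since
$\pi_1(B')\to\pi_1(F)$ is surjective, the projections of $G_y=\bigoplus G_j$ onto
its summands extend to flat endomorphisms of $G$ over $F$. By (\ref{config})(2)
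they commute with $\Theta$. Hence
$$
\Theta G_j\subseteq G_j\cap\cR_y^{j+1}G_y=0,
$$
and $\Theta=0$.

The possible curves $B'$ cover a dense subset of $F$, so the Higgs field of $G$
vanishes on $\partial_p$ everywhere. The monodromy of $G$ on the curve
$C-\{p'\}$ is therefore unitary. By (\ref{mochizuki})(4), this monodromy is the
action of $P(\Sigma,c)/\langle\tau_c\rangle$ on $\Gr^{W(\fc)}V$. That group is
generated by elements $\tau_e\tau_d^{-1}$, where $d$ and $e$ are disjoint and
non-separating. These are unipotent, and a unipotent unitary matrix is the
identity. Thus $P(\Sigma,c)$ acts trivially on $\Gr^{W(\fc)}V$. This proves
Proposition~\ref{push}. \qed

\section{Subsurfaces of Genus Two}
\label{genus_two}

A {\it curve of genus $k$} will mean one that bounds a subsurface of genus $k$
not containing the marked point. View $S$ as a sphere with handles
$H_1,\dots,H_g$ attached in a row. Let $\delta_i=\partial H_i$. For $1\le i<g$,
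let $S_i$ be the standard unmarked subsurface of genus 2 that contains $H_i$ and
$H_{i+1}$, and let $\gamma_i=\partial S_i$. For a subsurface $\Sigma$, let
$\Gamma(\Sigma)\subseteq\Gamma$ be the group of mapping classes supported on it.

The group $\Gamma$ is generated by the twists about the Lickorish curves
\cite[\S4.4]{farb-margalit}. These are a meridian $m_i$ and a longitude in each
$H_i$, together with curves $e_i\subset S_i$ such that $m_i$, $e_i$, $m_{i+1}$
bound a pair of pants. In particular, the $\Gamma(S_i)$ generate $\Gamma$.

\begin{proposition}\label{small}
All curves of genus 1 and 2 are unipotent. The normal closure $K_i$ of
$\tau_{\delta_i}$ in $\Gamma(S_i)$ acts unipotently.
\end{proposition}

\begin{proof}
We may take $i=1$. Let $\Sigma$ be the union of $S_1$ and the pair of pants
bounded by $m_2$, $e_2$, $m_3$. It has genus 2 and two boundary components,
$c=m_3$ and $c'$. Its complement is connected and has genus $g-3\ge 2$. Let $c''$
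be a curve in the complement which, with $c'$, bounds an annulus containing the
marked point. The curves $c$, $c'$, $c''$ are non-separating, so they form a
unipotent system. By (\ref{push}), the group $P=P(\Sigma,c)$ acts unipotently.

If $d$ is $\delta_1$ or $\gamma_1$, then $c$ and $d$ bound a pair of pants in
$\Sigma$ whose third boundary curve $e$ is non-separating. The commuting elements
$\tau_e$ and $\tau_e\tau_d^{-1}\in P$ are unipotent, and so $d$ is unipotent. This
proves the first assertion.

Let $\Lambda$ be the subgroup of $\Gamma$ generated by the image of $P$ and by
$\Gamma(S-S_1)$. We claim that $\Lambda=\Gamma$. Every Lickorish curve other than
$e_2$ lies in $S_1$ or in its complement, and $\tau_{e_2}\tau_{m_2}^{-1}\in P$. So
$\Lambda$ and $\Gamma(S_1)$ together generate $\Gamma$. Since $\Gamma(S_1)$
normalizes $\Lambda$, the subgroup $\Lambda$ is normal in $\Gamma$. It contains a
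non-separating twist, which proves the claim.

Denote the lower central series of $P$ by $P_j$, and choose $l$ such that
$\rho(P_l)=1$. The group $K_1$ is generated by separating twists. It therefore
acts trivially on $H_1(\widehat\Sigma)$, and hence on each graded quotient of the
lower central series of $\pi_1(\widehat\Sigma)$. It also fixes $\tau_c$. So it
acts trivially on the successive quotients of the normal series
$$
P=\langle\tau_c\rangle P_1\supseteq\langle\tau_c\rangle P_2\supseteq\dots
\supseteq\langle\tau_c\rangle P_l\supseteq P_l.
$$
By Kaloujnine's theorem on stability groups, the image of $K_1$ in $\Aut(P/P_l)$
is nilpotent. If $J$ is the kernel of this action, then $\rho(J)$ commutes with
$\rho(P)$ and with $\rho(\Gamma(S-S_1))$. By the claim, $\rho(J)$ is central in
$\rho(\Gamma)$. Thus $\rho(K_1)$ is nilpotent.

Finally, $\rho(K_1)$ is generated by unipotent matrices, so its Zariski closure is
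connected. By the Lie--Kolchin theorem it is triangular in some basis, and is
therefore unipotent.
\end{proof}

\section{Invariance of the Weight Filtration}
\label{proof}

Now that some separating curves are known to be unipotent, we can apply
(\ref{push}) to them. For a curve $\gamma$ of genus $k$, write $P_\gamma$ for
$P(\Sigma,\gamma)$, where $\Sigma$ is the side of $\gamma$ that contains the marked
point. We call this side the {\it outside} of $\gamma$.

\begin{lemma}\label{pants}
All curves of genus $\le 4$ are unipotent. Suppose that $\fc\cup\{e\}$ is a
unipotent system, that $\gamma,d\in\fc$, and that $\gamma$ has genus 2 or 3. If
$\gamma$, $d$, $e$ bound an unmarked pair of pants outside $\gamma$, then
$W(\fc\cup\{e\})=W(\fc)$.
\end{lemma}

\begin{proof}
Suppose that $k$ is 2 or 3 and that a curve $\gamma$ of genus $k$ is unipotent.
Since $g-k\ge 2$, Proposition~\ref{push} shows that $P_\gamma$ acts unipotently.
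This group contains an element $\tau_e\tau_d^{-1}$, where $d$ and $e$ are disjoint
curves of genus 1 and $k+1$. So curves of genus $k+1$ are unipotent. Starting from
(\ref{small}), we obtain the first assertion, and also that $P_\gamma$ acts
unipotently whenever $\gamma$ has genus 2 or 3.

In the second assertion, $\tau_e\tau_d^{-1}$ lies in the normal subgroup
$P_\gamma\cap\Gamma_\fc$ of $\Gamma_\fc$. It is thus trivial on $\Gr^{W(\fc)}V$, as
is $\tau_d$. Now apply (\ref{absorb}).
\end{proof}

For curves disjoint from the handles, write
$$
W[\gamma,\gamma',\dots]=W(\{\delta_1,\dots,\delta_g,\gamma,\gamma',\dots\}).
$$

\begin{proposition}\label{invariant}
The filtration $W[\gamma_i]$ is independent of $i$ and is invariant under $\Gamma$.
\end{proposition}

\begin{proof}
Suppose that $|i-j|\ge 2$. In the complement of the handles, choose a curve $\beta$
of genus 4 that bounds a pair of pants with $\gamma_i$ and $\gamma_j$. Inside it,
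choose a curve $\epsilon$ of genus 3 such that $(\gamma_i,\delta_j,\epsilon)$ and
$(\epsilon,\delta_{j+1},\beta)$ each bound a pair of pants. Each of the following
equalities is an instance of (\ref{pants}), with $(\gamma,d,e)$ as shown on the
right.
\begin{align*}
W[\gamma_i] &= W[\gamma_i,\epsilon]
 && (\gamma_i,\delta_j,\epsilon)\\
W[\gamma_i,\epsilon] &= W[\gamma_i,\epsilon,\beta]
 && (\epsilon,\delta_{j+1},\beta)\\
W[\gamma_i,\beta] &= W[\gamma_i,\epsilon,\beta]
 && (\gamma_i,\delta_j,\epsilon)\\
W[\gamma_i,\beta] &= W[\gamma_i,\gamma_j,\beta]
 && (\gamma_i,\beta,\gamma_j)\\
W[\gamma_i,\gamma_j] &= W[\gamma_i,\gamma_j,\beta]
 && (\gamma_i,\gamma_j,\beta)
\end{align*}
Thus $W[\gamma_i]=W[\gamma_i,\gamma_j]$, and by symmetry this equals $W[\gamma_j]$.
Since $g\ge 5$, the graph on $\{1,\dots,g-1\}$ in which $i$ and $j$ are joined when
$|i-j|\ge 2$ is connected. So $W[\gamma_i]$ is independent of $i$.

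Let $\fc$ consist of $\gamma_i$ and the $\delta_j$ with $j\neq i,i+1$. The subgroup
$K_i$ is normal in $\Gamma_\fc$, contains the twists about $\delta_i$ and
$\delta_{i+1}$, and acts unipotently by (\ref{small}). By (\ref{absorb}),
$W[\gamma_i]=W(\fc)$. This is preserved by $\Gamma(S_i)\subseteq\Gamma_\fc$. The
result follows as the $\Gamma(S_i)$ generate $\Gamma$.
\end{proof}

\begin{corollary}\label{semisimple}
The representation $\rho$ is the pullback of a rational representation of $Sp_g$.
\end{corollary}

\begin{proof}
Since $V$ is semisimple, (\ref{invariant}) implies that it is isomorphic to
$\Gr^{W[\gamma_1]}V$ as a $\Gamma$ module. So the twists about $\delta_1$ and
$\gamma_1$ lie in the kernel of $\rho$. Johnson \cite{johnson:gen,johnson:kernel}
proved that the quotient of the Torelli group by the normal closure of these two
twists is abelian, and that the Torelli group is generated by bounding pair maps
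$\tau_e\tau_d^{-1}$, where $d$ and $e$ are disjoint and non-separating. The image of
the Torelli group is thus generated by commuting unipotent matrices. Being normal,
it is trivial. So $\rho$ is a representation of $Sp_g(\Z)$ in which transvections
are unipotent. It is rational by superrigidity, as recalled in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
To show that (1) implies (2), we may assume that the representation $V$ is
irreducible. The case of $\Gamma_g^1$ is (\ref{semisimple}), and $\Gamma_g$ is a
quotient of $\Gamma_g^1$. In the case of $\Gamma_{g,1}$, the boundary twist acts as a
scalar, so $\End V$ is a semisimple representation of $\Gamma_g^1$ that satisfies
(1). The Torelli group therefore acts on $V$ by scalars. These are trivial as
bounding pair maps are unipotent, and we conclude by superrigidity as before.

If (2) holds, the Zariski closure of the image of the mapping class group in
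$GL(V)\times Sp_g$ is an extension of $Sp_g$ by a unipotent group. This gives (3), by
the universal property of the relative completion. Finally, an element of the relative
completion whose image in $Sp_g$ is unipotent is itself unipotent, so (3) implies (1).
\end{proof}

\section{Applications}
\label{applications}

\subsection{Classification by linear algebra}
Let $\G_g$ be the relative completion of $\Gamma_g$ over $\C$, $\U_g$ its prounipotent
radical, and $\fu_g$ the Lie algebra of $\U_g$. We use the following results of Hain
(\cite{hain:torelli} for $g\ge 6$, \cite{hain:kahler} for $g\ge 4$). There is a splitting
$\G_g\cong Sp_g\ltimes\U_g$, and $\fu_g$ is equivariantly isomorphic to the degree
completion of the graded Lie algebra
$$
\L(V(\lambda_3))/(Q_g),
$$
where $\L$ denotes the free Lie algebra. The image of the Torelli group spans the degree
one part $V(\lambda_3)$.

\begin{proof}[Proof of Theorem~\ref{linear_algebra}]
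By (\ref{main}) and this presentation, the representations in question correspond to
those pairs $(V,x)$ for which all sufficiently long products of the operators $x(a)$
vanish. We show that every pair has this property.

Introduce a formal parameter $\hbar$. Since the relations are homogeneous, $\hbar x$
extends to a continuous equivariant homomorphism $\fu_g\to\hbar\End V[[\hbar]]$. We
obtain a representation
$$
\rho_\hbar:\Gamma_g\to GL(V[[\hbar]]).
$$
Its matrix entries lie in a finitely generated field, which can be imbedded in $\C$. The
eigenvalues of a Dehn twist are therefore roots of unity \cite{bridson,aramayona-souto}.
So its characteristic polynomial is independent of $\hbar$. Setting $\hbar=0$, we see
that the twist is unipotent. By (\ref{main}),
$$
(\rho_\hbar(\phi_1)-1)\cdots(\rho_\hbar(\phi_n)-1)=0
$$
for all $\phi_1,\dots,\phi_n$ in the Torelli group, where $n=\dim V$. The coefficient of
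$\hbar^n$ is $x(a_1)\cdots x(a_n)$, where $a_j\in V(\lambda_3)$ is the class of $\phi_j$.
Since these classes span, the result follows.
\end{proof}

\subsection{Families over moduli space}

\begin{proof}[Proof of Theorem~\ref{geometric}]
A small loop about $\Delta_0$ is a non-separating Dehn twist. The monodromy of a polarized
variation $\V$ is semisimple. By (\ref{main}), it is a sum of representations
$V(\lambda)$. These are absolutely irreducible and defined over $\Q$. By the theorem of
the fixed part \cite{schmid}, the space $A_\lambda$ of maps of local systems
$\V(\lambda)\to\V$ has a Hodge structure for which the evaluation map
$\bigoplus\V(\lambda)\otimes A_\lambda\to\V$ is an isomorphism of variations.

Now take $\V$ to be the first cohomology of an abelian scheme. Semistable reduction implies
that its monodromy about $\Delta_0$ is unipotent. If $\lambda=\sum n_k\lambda_k$ and
$w=\sum k\,n_k$, then $\V(\lambda)$ has weight $w$ and contains the Hodge types $(w,0)$ and
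$(0,w)$. Since $\V$ has only the types $(1,0)$ and $(0,1)$, the only possibilities are
$\lambda=0$ and $\lambda=\lambda_1$, and $A_{\lambda_1}$ has type $(0,0)$. The result
follows, as an abelian scheme is determined up to isogeny by its rational variation of
Hodge structure.
\end{proof}

\end{document}
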